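\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Finitary isomorphisms via inducing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the lift of a finite entropy Gibbs measure to a tower is finitarily isomorphic to a Bernoulli shift if and only if the inducing time is aperiodic and has an exponential tail. Under a moment condition, which holds for bounded potentials, we construct an isomorphism with any finite Bernoulli shift of the same entropy whose coding radius has tail $O(n^{-1/2})$ in both directions. This order is optimal when the informational variances differ. The results apply to inducing schemes of hyperbolic type and to all H\"older equilibrium measures on mixing shifts of finite type.
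\end{abstract}

\maketitle

\section*{Introduction}

Equilibrium measures of H\"older potentials on mixing Axiom A basic sets are isomorphic to Bernoulli shifts \cite{Bo}. Analogous results hold on countable Markov shifts \cite{Sa2,Da}; see also \cite{Au} for recent work on Bernoullicity. A non-uniformly hyperbolic system is often described by a tower, and then only the induced potential is regular. In this setting Shahidi and Zelerowicz \cite{SZ} proved that the lifted equilibrium measure is Bernoulli whenever it is mixing. Their proof goes through Ornstein's theory, so the isomorphism is only known to be measurable.

It is natural to ask for a \emph{finitary} isomorphism, in which each symbol of either process is read from a finite window of the other. Keane and Smorodinsky constructed one between any two Bernoulli shifts, or finite mixing Markov chains, of equal entropy \cite{KS1,KS2}. Rudolph \cite{Ru1,Ru2} treated countable chains with exponential return times, and Spinka \cite{Sp} gave a direct proof. These processes have a state that makes past and future independent. A Gibbs measure generally has none. Such measures can be obtained as finitary \emph{factors} of independent processes by perfect simulation \cite{CFF}, but Gabor \cite{Ga1} showed that a finitary factor of an independent process need not be finitarily Bernoulli. We know of no finitary isomorphism theorem for general H\"older potentials, even on a full shift.

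Our first result identifies the towers for which the theorem of \cite{SZ} holds in the finitary category.

\begin{TheoremA}
A lifted Gibbs measure of finite entropy is finitarily isomorphic to a Bernoulli shift if and only if the inducing time has greatest common divisor $1$ and an exponential tail.
\end{TheoremA}

The second result concerns the size $R$ of the window. Harvey and Peres \cite{HP} showed that $\EE R^{1/2}=\infty$ for every finitary map between Bernoulli shifts of equal entropy and different informational variances. Meshalkin's code \cite{Me} has tail of order $n^{-1/2}$ for one special pair. For a general pair of Bernoulli shifts, the best result we know is Gabor's, described in \cite[Section 1]{Ga2}: all moments of order less than $1/2$ can be made finite. We reach the endpoint, and do so for Gibbs measures.

\begin{TheoremB}
In the situation of Theorem A, suppose that the information function of the base has finite moments of all orders. Then the isomorphism with any finite Bernoulli shift of the same entropy can be chosen so that $\PP(R>n)=O(n^{-1/2})$ in both directions. If the informational variances differ, no isomorphism achieves $o(n^{-1/2})$.
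\end{TheoremB}

Our code keeps one real number as a stack. Independent letters are pushed onto it, and symbols of the tower are popped from it. These are the operations of Duda's asymmetric numeral systems \cite{Du}, as used in bits-back coding \cite{TBB}, and they can be viewed as a real-valued form of Meshalkin's matching. The main work is to show that a stationary stack forgets its initial content although the two entropies are equal. We cut time into cycles during which the output does not depend on that content, and arrange that the stack loses height on average in each cycle. The height fluctuates by only $O(\sqrt n)$ in time $n$, so there can be only $O(\sqrt n)$ cycles. We also use coupling in the spirit of \cite{CFF}, the mass transport principle, and a regularization of return times modelled on \cite{AS}.

We do not treat infinite entropy or weaker regularity than local H\"older continuity. When the variances agree, faster codes may exist \cite{HP}, and we make no claim of optimality.

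Section \ref{sec:def} defines the objects, Section \ref{sec:main} states the results precisely, and Section \ref{sec:app} gives applications. The proofs are in Section \ref{sec:proofs}.

\section{Gibbs measures and associated towers}\label{sec:def}

\subsection{The base}
Let $S$ be a countable alphabet with at least two letters. We call a shift-invariant probability $\mu$ on $S^{\mathbb Z}$ a \emph{Gibbs measure} if the conditional probability $g(a|\omega)$ of the letter $a$, given the past $\omega$, has a positive version defined for all pasts such that
\[
|\log g(a|\omega)-\log g(a|\omega')|\le C\theta^N
\]
whenever $\omega$ and $\omega'$ have the same last $N\ge0$ letters. Here $0<\theta<1$. Gibbs measures of locally H\"older potentials on the full shift have this property \cite{Sa1,PSZ}. The same estimate then holds for conditional probabilities of words. In particular,
\begin{equation}\label{eq:qm}
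g(a|\omega)\asymp\mu[a],\qquad \mu[vw]\asymp\mu[v]\,\mu[w].
\end{equation}

\subsection{The tower}
Let $\tau:S\to\mathbb N$ be integrable, and extend it additively to words. Replace each letter $a$ by the string $(a,0),\dots,(a,\tau(a)-1)$. The lifted measure is the law of the resulting stationary process $Z=(Z_t)_{t\in\mathbb Z}$. Its entropy is $h=h(\mu)/\int\tau\,d\mu>0$. It is finite exactly when $\sum_a\mu[a]\,|\log\mu[a]|<\infty$.

\subsection{Finitary maps}
The \emph{coding radius} $R$ of a factor map between countable-valued processes is the least $n$ such that the input on $[-n,n]$ almost surely determines the output at $0$. The map is \emph{finitary} if $R<\infty$ almost surely. An isomorphism is finitary if both it and its inverse are. The bound $\PP(R>n)=O(n^{-1/2})$ survives precomposition with a map whose radius has an exponential tail, and postcomposition with a one-block map.

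For a positive probability vector $q$ on $\{0,\dots,d\}$, let $\cB(q)$ be the Bernoulli shift. Let $\sigma_q^2$ be the variance of the \emph{information} $-\log q(y)$.

\section{Main results}\label{sec:main}

\subsection{Conditions on the tower}
We use the following conditions.
\begin{itemize}
\item[\textbf{(T1)}] $\gcd\{\tau(a):a\in S\}=1$.
\item[\textbf{(T2)}] $\mu(\tau>n)\le Ce^{-cn}$ for some $C,c>0$.
\item[\textbf{(T3)}] $\sum_a\mu[a]\,|\log\mu[a]|^r<\infty$ for every $r\ge1$.
\end{itemize}
Under (T2) and (T3), minus the logarithm of the probability of the word $Z_0\dots Z_{n-1}$ satisfies a central limit theorem (Lemma \ref{lem:stat}). We write $\sigma^2$ for its asymptotic variance.

\subsection{Statements of main results}

\begin{theorem}\label{thm:A}
Suppose $h<\infty$. The following are equivalent.
\begin{enumerate}
\item Conditions (T1) and (T2) hold.
\item $Z$ is finitarily isomorphic to $\cB(q)$ for every $q$ of entropy $h$.
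\item $Z$ is a finitary factor of a countable-valued i.i.d.\ process.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
Assume (T1)--(T3), and let $q$ have entropy $h$.
\begin{enumerate}
\item There is an isomorphism from $Z$ to $\cB(q)$ such that it and its inverse satisfy $\PP(R>n)\le Cn^{-1/2}$.
\item If $\sigma\ne\sigma_q$, every finitary factor map from $Z$ onto $\cB(q)$ satisfies
\[
\liminf_{n\to\infty} n^{-1/2}\,\EE\min(R,n)>0 .
\]
\end{enumerate}
\end{theorem}

\section{Applications}\label{sec:app}

\subsection{Inducing schemes of hyperbolic type}
Let $f$ be a continuous map of a compact metric space, with finite topological entropy. Suppose it has an inducing scheme $\{S,\tau\}$, $|S|\ge2$, and a potential $\varphi$ satisfying Conditions (I1)--(I5) and (P1)--(P4) of \cite{SZ}. By \cite{PSZ,SZ}, the normalized induced potential $\varphi^+$ has a Gibbs measure $\nu$. Its lifts are the equilibrium measures $\mu_{\hat\varphi}$ of the tower and $\mu_\varphi$ of $f$, and these have the same finite entropy.

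\begin{corollary}
The tower with the measure $\mu_{\hat\varphi}$, coded by the partition into sets $J\times\{k\}$, is finitarily isomorphic to every $\cB(q)$ of the same entropy. The system $(f,\mu_\varphi)$ is Bernoulli, and is the image of $\cB(q)$ under a factor map that is continuous on a set of full measure. No mixing assumption is needed. If $\varphi$ is bounded below, Theorem \ref{thm:B} applies.
\end{corollary}

\begin{proof}
Condition (I5) is (T1). The Gibbs property gives $\nu(J)\asymp\sup_Je^{\varphi^+}$, so (P4) implies (T2). If $\varphi$ is bounded below, then $-\log\nu(J)\le C\tau(J)$, which gives (T3). The projection from the symbolic tower is continuous, and factors of Bernoulli shifts are Bernoulli \cite{Or}.
\end{proof}

\subsection{Uniformly hyperbolic systems}

\begin{corollary}
The conclusions of Theorem \ref{thm:B} hold for the equilibrium measure of any H\"older potential on a nontrivial mixing shift of finite type. In particular they hold for every finite Bernoulli shift. A H\"older equilibrium measure on a nontrivial mixing Axiom A basic set is isomorphic to a Bernoulli shift by a homeomorphism between sets of full measure.
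\end{corollary}

\begin{proof}
Let $S$ be the set of first return loops to a state, and $\tau$ their length. The induced measure is Gibbs and satisfies (T1)--(T3). The original process is a one-block function of $Z$, and $Z$ is a finitary function of it with exponential tail. For the last assertion use a Markov partition \cite{Bo}.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}
Put $X_t=a$ if $Z_t=(a,\tau(a)-1)$, and $X_t=*$ otherwise. Then $Z_t$ is determined by $X$ between time $t$ and the first time $t^+\ge t$ with $X_{t^+}\ne*$.

A \emph{past} of $X$ is a pair $\xi=(\omega,j)$, where $\omega$ lists the completed letters and the \emph{age} $j$ is the number of final stars. With $\bar g_n(\omega)=\sum_{\tau(a)\ge n}g(a|\omega)$, the law of the next symbol is
\[
p(*|\xi)=\frac{\bar g_{j+2}(\omega)}{\bar g_{j+1}(\omega)},\qquad
p(a|\xi)=\frac{g(a|\omega)}{\bar g_{j+1}(\omega)}\quad\text{if }\tau(a)=j+1 .
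\]
Set
\[
I_n=-\sum_{0\le t<n}\log p(X_t|X_{<t}),\qquad \Omega(n)=\sqrt n+\EE\max_{k\le n}|I_k-kh| .
\]
By stationarity, $\Omega(kn)\le k\,\Omega(n)$.

\begin{lemma}\label{lem:stat}
Assume (T2) and $h<\infty$.
\begin{enumerate}
\item $I_n/n\to h$ almost surely, and $\Omega(n)=o(n)$. For each $\e>0$, the probability that $I_n<(h-\e)n$ is exponentially small.
\item Assume also (T3). Then $\|\max_{k\le n}|I_k-kh|\|_r\le C_r\sqrt n$ for all $r$, and $(I_n-nh)/\sqrt n$ converges in law to $N(0,\sigma^2)$. Also $\|\EE[I_n-nh\,|\,X_{<0}]\|_1\le C$. The difference between $I_n$ and minus the logarithm of the probability of $Z_0\dots Z_{n-1}$ is bounded in $L^1$. If $\sigma=0$, then $\mu$ is the product measure with weights $e^{-h\tau(a)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims are the ergodic theorem. The variables $\psi_i=-\log g(\omega_i|\omega_{<i})-h\tau(\omega_i)$ have mean zero, and $\EE[\psi_0|\omega_{<0}]$ is bounded and H\"older. The transfer operator has a spectral gap on bounded H\"older functions \cite{AD,Sa1}. Hence $\chi_i=\sum_{k\ge0}\EE[\psi_{i+k}|\omega_{<i}]$ is bounded, and $m_i=\psi_i+\chi_{i+1}-\chi_i$ are martingale differences.

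The terms of $I_n$ that come from one letter add up to $-\log g$. So $I_n-nh$ is the sum of the $m_i$ over the letters inside $[0,n)$, plus a bounded term, plus contributions from the two letters at the ends. Each of these two contributions is at least $-h\tau$. Under (T3) they are bounded in every $L^r$.

We have $-m_i\le C+h\tau(\omega_i)$. By \eqref{eq:qm} and dominated convergence, $\EE[e^{-sm_i}|\omega_{<i}]\le1+o(s)$ uniformly as $s\downarrow0$. Doob's inequality then gives the exponential bound. The three estimates in (2) follow from Burkholder's inequality, the martingale central limit theorem, and optional stopping, with $\sigma^2=\EE m_0^2/\int\tau\,d\mu$. The comparison with $Z$ follows from the Gibbs estimate for words.

If $\sigma=0$, then $\mu[w]\asymp e^{-h\tau(w)}$. Summing over words of a given length shows that $\sum_ae^{-h\tau(a)}=1$. Thus $\mu$ and the product measure are equivalent and ergodic, hence equal.
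\end{proof}

To \emph{induce on a letter} $b$ is to take as new letters the words $vb$ in which $v$ contains no $b$. The new measure is Gibbs. The number of old letters in a new one has an exponential tail, so (T1), (T2), (T3) and finite entropy are each inherited under (T2). The numbers $h$ and $\sigma$ do not change. The new process $X$ is a finitary function of the original $Z$ with exponential tail, and the original $Z_t$ is still determined by $X_{[t,t^+]}$.

\begin{lemma}\label{lem:reg}
Assume (T1), (T2) and $h<\infty$. Let $q$ have entropy $h$, with $q(0)=\max q$. Suppose that $q$ is not uniform, or that (T3) holds and $\sigma>0$. After inducing twice we may assume the following.
\begin{enumerate}
\item For some $r_0\ge1$ and all large $n$, $\mu(\tau=n+r_0)\ge c\,\mu(\tau\ge n)>0$.
\item For every $A$ there is a letter $a$ with $\tau(a)>A$ and $\sup_\xi p(a|\xi)<q(0)^{\tau(a)+A}$.
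\end{enumerate}
\end{lemma}

\begin{proof}
Induce once, so that the alphabet is infinite. The quantity $-\log\mu[w]+\tau(w)\log q(0)$ is unbounded above. This follows from the ergodic theorem if $-\log q(0)<h$, and from the central limit theorem if $q$ is uniform. By \eqref{eq:qm} there are a word $w_0$ and $\gamma>0$ such that
\[
\mu[w_0^k]\le(q(0)e^{-2\gamma})^{k\tau(w_0)},\qquad \mu(\tau\ge n)\le Ce^{-2\gamma n}.
\]

For a letter $b$, let $F(n)$ be the sum of $\mu[v]$ over words $v$ with $\tau(v)=n$ that contain no $b$. Then $F(n+n')\ge c_0F(n)F(n')$, where $c_0$ does not depend on $b$. The corresponding sums over all words have Ces\`aro limit $1/\int\tau\,d\mu$. So there is an $r$ for which the sum over all words exceeds $c_0^{-1}e^{-\gamma r}$.

Choose $b$ outside a large finite set of letters. We can ensure that $c_0F(r)\ge e^{-\gamma r}$, that $b$ does not occur in $w_0$, and that $F(n)>0$ for all $n\ge r_0$, for some $r_0\ge1$. Then $F(n)\ge ce^{-\gamma n}$ for $n\ge r_0$. Hence $F(i)\le Ce^{\gamma(n-i)}F(n+r_0)$ for $i<n$.

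Split a word with $\tau\ge n$ at the letter where its length first reaches $n$. Since $\sum_jF(j)<\infty$, we get
\[
\sum_{j\ge n}F(j)\le C\sum_{i<n}F(i)e^{-2\gamma(n-i)}\le CF(n+r_0).
\]
After inducing on $b$, the probability that $\tau=n+\tau(b)$ is comparable to $F(n)$. This proves (1). For (2), the letter $a=w_0^kb$ satisfies
\[
p(a|\xi)\le C\mu[w_0^k]/F(k\tau(w_0))\le C(q(0)e^{-\gamma})^{k\tau(w_0)} .\qedhere
\]
\end{proof}

From now on the alphabet is as in Lemma \ref{lem:reg}, and $Z$ denotes the original tower process. Fix a letter $a_0$ of minimal length $\ell$. There are constants $c_1,c_2>0$ and $n_0$ with the following properties.
\begin{itemize}
\item[\textbf{(X1)}] If two pasts have the same age and the same last $N$ letters, the probabilities they give to any word have ratio $e^{O(\theta^N)}$.
\item[\textbf{(X2)}] Always $p(*|\xi)\ge2c_1$. At ages at least $n_0$, $1-p(*|\xi)\ge2c_1$. At age $\ell-1$, $p(a_0|\xi)\ge2c_1$.
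\item[\textbf{(X3)}] Given any past, each word of length $n$ has probability at most $Ce^{-cn}$. The same bound holds for the event that fewer than $c_2n$ of the next $n$ symbols differ from $*$.
\end{itemize}
Here (X1) is the Gibbs estimate, and (X2) follows from Lemma \ref{lem:reg}(1) and \eqref{eq:qm}. Property (X3) follows by applying (X2) to blocks of $n_0+1$ symbols.

\subsection{The stack code}
Let $q$ have entropy $h$, with $q(0)=\max q$, and put $\beta=\max_y(-\log q(y))$. We treat two cases together.
\begin{itemize}
\item[\textbf{Case I.}] (T3) holds, and either $q$ is not uniform or $\sigma>0$.
\item[\textbf{Case II.}] $d$ is even and $q(0)>q(1)=\dots=q(d)$.
\end{itemize}
We shall choose a small $\e>0$, then a small $\delta>0$, and then a large integer $L$. Constants $C,c$ do not depend on $\delta$ or $L$, while $C_L,c_L$ may. Put $K=2\lfloor L^{0.1}\rfloor$. Let $B=O(K)$ be the least integer $B\ge2$ with $q(0)^B\le\theta^K$. Put $M=L^{0.3}$ in Case I, and $M=\delta L$ in Case II.

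\subsubsection*{Intervals}
By Lemma \ref{lem:reg}, choose a letter $a_+$, independent of $L$, and a letter $a_-$ such that
\begin{align*}
&\tau(a_+)>\ell, && p(a_+|\cdot)<q(d),\\
&\tau(a_-)>\max(2L,\tau(a_+)), && p(a_-|\cdot)<q(0)^{\tau(a_-)+L+1}<c_1 .
\end{align*}
For each past $\xi$, divide $[0,1]$ into closed intervals $\cI(x|\xi)$ of lengths $p(x|\xi)$, in an order that depends only on the age. The letters are laid down from the right end, starting with $a_0$ or $a_+$ at the ages where these can occur. The interval of $*$ lies to their left. The one exception is $a_-$, which is placed at the left end.

By (X1), for pasts with the same age and the same last $N$ letters, corresponding endpoints differ by at most $C_1\theta^N$, where $C_1\ge1$. Divide $[0,1]$ also into intervals $\cJ(0),\dots,\cJ(d)$, from left to right, of lengths $q(y)$.

\subsubsection*{Operations}
A \emph{state} is a pair $(\xi,u)$ with $u\in[0,1]$.
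\begin{itemize}
\item A \emph{pop} outputs the symbol $x$ with $u\in\cI(x|\xi)$, ties being broken by a fixed rule. It appends $x$ to $\xi$ and applies to $u$ the increasing affine map of $\cI(x|\xi)$ onto $[0,1]$.
\item A \emph{push} of $y$ applies to $u$ the increasing affine map of $[0,1]$ onto $\cJ(y)$.
\end{itemize}
The \emph{height} rises by $-\log q(y)$ at a push and falls by $-\log p(x|\xi)$ at a pop. So a sequence of operations acts on $u$ with slope $e^{-H}$, where $H$ is the change of height.

\subsubsection*{Codewords}
The \emph{short} codeword is the one-letter word $0$. A \emph{long} codeword is a word $y_1\dots y_L$ with $y_L\neq0$. The products of the $q$-probabilities of the letters form a probability distribution on codewords.

Each codeword has a program, whose number of pops is its \emph{duration}. The program of the short codeword is: pop, then push $0$. A long codeword has duration $L$ in Case I, and $L+(-1)^{y_L}\lfloor\e L\rfloor$ in Case II. In both cases the mean duration equals the mean number of letters. The program of a long codeword pushes its letters in order, in five stages.
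\begin{enumerate}
\item Do $K$ times: push $B$ letters, then pop. Then push $B$ more letters. The end of this stage is the \emph{birth} of the codeword.
\item For $j=1,\dots,L_2$: pop, then push $1+\lfloor\e j\rfloor-\lfloor\e(j-1)\rfloor$ letters. Here $L_2$ is the largest integer with $B(K+1)+L_2+\lfloor\e L_2\rfloor\le(1-\e)L$.
\item Push the remaining $m\sim\e L$ letters other than $y_L$ as a single word. For this push, the intervals of the words of length $m$ are arranged by decreasing probability, with $0^m$ first.
\item Perform the remaining pops. There are at least $\e L/2$ of them. The \emph{checkpoint} is the moment when $n_1=n_0+1+\tau(a_+)$ of them are left.
\item Push $y_L$.
\end{enumerate}
A \emph{run} is the result of applying successive programs to some initial state.

\subsubsection*{The stationary run}
Let $\mu^-$ be the law of $X_{<0}$. The measure $\mu^-\times\mathrm{Leb}$ is preserved by a pop, and by a push of an independent $q$-distributed letter or word. Start from this measure and apply an independent codeword. Conditionally on its last letter, the state has law $\mu^-\times\mathrm{Leb}$ before every pop and before the final push. The last letter has law $q$, so the measure is invariant.

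Hence there is a two-sided stationary \emph{reference run}, driven by i.i.d.\ codewords $(\mathsf C_i)_{i\in\mathbb Z}$. Denote its law by $\PP_0$. We count time by pops, with $\mathsf C_0$ starting at time $0$. Let $\PP$ be the time-stationary version, obtained by weighting $\mathsf C_0$ by its duration and placing the origin uniformly in it. Then $\PP_0\le2L\,\PP$. Under $\PP$ the outputs before time $0$ have law $\mu^-$, so the outputs form the process $X$.

Let $W_t$ record the codeword in progress at time $t$ and the position in it. This is a finite mixing Markov chain. In Case I, write the letters of each codeword at the times of its pops, and call the result $Y$. Read from right to left, the codewords form a complete prefix code, so $Y$ has law $\cB(q)$. An occurrence of $0^L$ in $Y$ begins with a short codeword, and so determines the parsing to its left. Thus $W$ is a finitary function of $Y$ with exponential tail, and $Y$ is a one-block function of $W$. It also follows, in both cases, that the sequence of letters under $\PP_0$ is an i.i.d.\ sequence conditioned on an event of probability at least $1/L$.

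\begin{proposition}\label{prop:main}
For suitable $\e,\delta,L$, the processes $Z$ and $W$ are finitary functions of each other under $\PP$. In Case I, both coding radii have tail $O(n^{-1/2})$.
\end{proposition}

The next four subsections prove this proposition.

\subsection{Cycles}
Number the pops of a long codeword from $0$. The codeword \emph{couples} if the runs from all initial states have the same outputs at pops $K/2,\dots,K-1$, and these outputs are not all stars.

\begin{lemma}\label{lem:couple}
The probability that a long codeword fails to couple tends to $0$ as $L\to\infty$. In Case I it is $O(L^{-r})$ for every $r$.
\end{lemma}

\begin{proof}
Before pop $t$ of stage 1, the last $B$ letters confine $u$ to an interval of length at most $\theta^K$. Choose a uniform point $U_t$ in that interval. The $U_t$ are i.i.d.\ uniform on $[0,1]$, and we extend them to an infinite sequence.

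Fix an integer $k$. A \emph{trial} first requires $n_0$ values of $U$ in the middle third of $(c_1,2c_1)$, followed by $1+k\ell$ values above $1-c_1/2$. By (X2), every run then outputs $*^{n_0}$, some letter, and $(*^{\ell-1}a_0)^k$.

After this pattern, pop symbols from the subsequent $U_t$, starting from the past of age $0$ whose letters are all $a_0$. Let $N_j$ be the number of letters among the first $j$ of these symbols. The trial fails at step $j$ if the point used is within $2C_1\theta^{k+N_j}$ of an endpoint of its interval. Until it fails, all runs output these same symbols.

The law of these symbols is at most $C$ times the stationary law. Minus the logarithm of the distance to the endpoints is the information of the symbol plus a variable with exponential tail. By (X1) and (X3), the probability of failure at step $j$ is therefore at most
\[
C\,\PP\bigl(I_1>c(k+j)-C\bigr)+Ce^{-c(k+j)} .
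\]
Since $\EE I_1<\infty$, these bounds sum to less than $1/2$ for large $k$. Fix such a $k$, and start a new trial after each failure.

The number of trials is geometric. The durations of failed trials are tight, uniformly in $L$, and in Case I they have bounded moments of all orders. So the successful trial completes its pattern before time $K/2$, outside an event of the stated probability. Finally, by (X3), the reference run outputs $K/2$ consecutive stars with exponentially small probability.
\end{proof}

We now define the \emph{cycle starting at $\mathsf C_s$}. If $\mathsf C_s$ is short, or is long and does not couple, the cycle dies in $\mathsf C_s$. Otherwise, consider all runs started at the beginning of $\mathsf C_s$, and measure the height of each from the birth of $\mathsf C_s$. The cycle dies in the first codeword $\mathsf C_i$, $i\ge s$, in which one of the following happens:
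\begin{itemize}
\item[(a)] two runs have different outputs at a pop after the birth of $\mathsf C_s$;
\item[(b)] $i>s$, $\mathsf C_i$ is long, and some run has height less than $M/2$ at the birth of $\mathsf C_i$;
\item[(c)] some run has height less than $M$ at the end of $\mathsf C_i$.
\end{itemize}
Its length is $\lambda=i-s+1$. Call the death \emph{early} if a long $\mathsf C_s$ does not couple, or (b) occurs, or (a) occurs in stage 1 or 2. These notions depend only on the codewords, and $\lambda$ is a stopping time.

By (b), the cycles that have survived up to a given codeword have reference birth heights that are $M/2$-separated. Let $O_n$ be the oscillation of the reference height over $n$ consecutive codewords. The information of a codeword minus $h$ times its duration is bounded and centered, so $\EE_0O_n\le C_L\Omega(n)$. Counting the cycles that start among $\mathsf C_{-n},\dots,\mathsf C_{-1}$ and survive $\mathsf C_{-1}$, we obtain
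\begin{equation}\label{eq:lambda}
\EE_0\min(\lambda,n)\le 2+\EE_0O_n\le C_L\Omega(n).
\end{equation}
In particular $\lambda<\infty$ almost surely.

We shall repeatedly use the following \emph{mass transport} identity, which is a consequence of stationarity. The probability that the cycle starting at $\mathsf C_0$ has a given property equals the expected number of cycles with that property that die in $\mathsf C_0$.

Let $\mathsf C_0$ be long. Along the reference run, let $H_t$ be the height just before pop $t$, measured from the birth. Let $e^{-D_t}$ be the distance from $u$ to the endpoints of the interval popped at time $t$. Let $N_t$ be the number of letters among the outputs $K/2,\dots,t-1$. Put $\eta_t=C_1\theta^{N_t}$ and
\[
G=\log\Bigl(\theta^K+\sum_{t\ge K}\eta_te^{H_t}\Bigr).
\]

\begin{lemma}\label{lem:error}
\begin{enumerate}
\item Suppose that $\mathsf C_0$ couples and that a run has the reference outputs from the birth up to, but not including, pop $t$. Then its height is $H_t+O(1)$, and its value $u'_t$ satisfies
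\[
|u'_t-u_t|+\eta_t\le e^{G-H_t}.
\]
In particular, it has the reference output at pop $t$ if $H_t-D_t>G$.
\item If $\e$ is small, there is $c_3>0$ such that $\PP_0(G>z-c_3K)\le CLe^{-c(z+K)}$ for all $z\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two pasts have the same age and share their last $N_t$ letters, so (X1) compares the heights. At the birth, $|u'-u|\le\theta^K$. The product of $|u'-u|$ with the exponential of the reference height is unchanged by a push. At a pop with equal outputs it grows by at most $\eta_te^{H_t}$, since the endpoints of the two intervals differ by at most $\eta_t$. Summing gives the claim.

(2) Before pop $K+j$, at most $(1+6\e)j$ letters have been pushed since the birth. Apply Lemma \ref{lem:stat}(1), (X3), and the Chernoff bound for the pushed letters. They give a variable $Q$ with $\PP_0(Q>z)\le CLe^{-cz}$ such that, for all $j$,
\[
H_{K+j}\le(6h+8)\e j+Q,\qquad N_{K+j}\ge c_2(j+K/2)-Q .
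\]
Fix $\e<1/20$ with $(6h+8)\e\le c_2|\log\theta|/2$. Then $G\le CQ+C-2c_3K$ for some $c_3>0$.
\end{proof}

For a long codeword, let $\Theta\ge0$ be the least number such that the following hold along the reference run.
\begin{itemize}
\item At each pop $t$ of stage 1, $D_t$ exceeds the height gained since the start of the codeword by at most $\Theta$. The net loss of height over stage 1 is at most $\Theta$.
\item At each pop $t$ of stage 2, $D_t-H_t\le\Theta$.
\item For each $j$, the last $j$ pops of stage 4 lower the height by at most $(h+1)j+\Theta$.
\end{itemize}
Put $\Theta=0$ for the short codeword.

\begin{lemma}\label{lem:theta}
As $L\to\infty$, $\Theta$ is tight and $\EE_0\Theta=o(L)$. In Case I all its moments are bounded.
\end{lemma}

\begin{proof}
Given the last letter, the outputs of the codeword have the stationary law and its other letters are i.i.d. In stage 2 we can write $D_{K+j}-H_{K+j}$ as the sum of three terms. They are a variable with exponential tail, the information of $j+1$ outputs, and minus the information of $j+\lfloor\e j\rfloor$ letters. This sum has drift $-\e hj$. Stage 1 is similar, with more letters pushed. The third condition also concerns sums with negative drift.

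The ergodic theorem gives tightness, and $\Omega(n)=o(n)$ gives $\EE_0\Theta=o(L)$. In Case I, apply Lemma \ref{lem:stat}(2) on dyadic ranges of $j$.
\end{proof}

\subsection{The drift estimate}
For a cycle that starts at a short codeword, put $\Gamma=\beta$. Otherwise put
\[
\Gamma=\beta B(K+1)+\max\Bigl(-L,\ \sup_{\text{runs}}\,(\text{height at the end of the cycle})\Bigr).
\]
This depends only on the codewords of the cycle. For every run it bounds the gain of height up to the end of the cycle, counted from the start of the cycle or from any moment of its first stage.

Call a long codeword \emph{good} if it ends in $d$, it couples, all runs agree in stage 2, and every run has height at most $-L^{0.4}$ at the checkpoint. A cycle that starts at a good codeword has length one.

\begin{proposition}\label{prop:drift}
If $\delta$ is small and $L$ is large, a good codeword exists, and
\[
\EE_0\Gamma+K+2+L\,\PP_0(\mathrm{early})\le-1 .
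\]
\end{proposition}

\begin{proof}
\emph{Step 1: early deaths.} Suppose that the first codeword couples. By Lemma \ref{lem:error}, a disagreement in its stage 2 requires $\Theta\ge-G$.

Now consider an earlier cycle, with $G\le0$, that dies early in $\mathsf C_0$. Let $H\ge M$ be its reference height at the start of $\mathsf C_0$, and let $\Theta$ refer to $\mathsf C_0$. Lemma \ref{lem:error} gives $H\le M/2+C+2\Theta$. Hence $\Theta\ge M/5$ and $H\le5\Theta$. By separation there are at most $10\Theta/M$ such cycles. Mass transport gives
\begin{multline*}
\PP_0(\mathrm{early})\le\PP_0(\text{long, no coupling})+\PP_0(G>-c_3K)\\
+\PP_0(\Theta\ge c_3K)+\EE_0\bigl[10\Theta/M;\ \Theta\ge M/5\bigr].
\end{multline*}
By Lemmas \ref{lem:couple}--\ref{lem:theta}, this is $O(L^{-2})$ in Case I and $o(1)$ in Case II.

\emph{Step 2: the height after a disagreement.} If (a) occurs in the codeword where the cycle dies, let $t$ be the first pop at which it occurs. Let $\Lambda$ be the positive part of the supremum, over all runs, of the height just after pop $t$. Otherwise put $\Lambda=0$. We claim that
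\begin{equation}\label{eq:Lambda}
\EE_0\Lambda\le C\log L .
\end{equation}

Let $(\xi,u)$ be the reference state before pop $t$, and let $\rho_x$ be the distance from $u$ to the endpoints of $\cI(x|\xi)$. If some run outputs $x$, then $\rho_x\le e^{G-H_t}$ by Lemma \ref{lem:error}. For the reference output, this holds because some other run disagrees. The height of a run after it outputs $x$ is at most $H_t+\log p(x|\xi)+C$. So if $\Lambda>z+C$ and $G\le z/2$, there is an $x$ with
\[
z-\log p(x|\xi)<H_t\le z/2-\log\rho_x .
\]
Put $\zeta_x=\log(p(x|\xi)/\rho_x)$. By separation, the number of cycles for which this happens at a given pop of $\mathsf C_0$ is at most
\[
\sum_x(2+\zeta_x-z/2)\one_{\{\zeta_x\ge z/2\}} .
\]
Given $\xi$, the point $u$ is uniform, so $\PP_0(\zeta_x\ge y\,|\,\xi)\le4p(x|\xi)e^{-y}$. The sum therefore has mean at most $Ce^{-z/2}$. There are at most $2L$ pops in $\mathsf C_0$. Mass transport and Lemma \ref{lem:error}(2) give $\PP_0(\Lambda>z+C)\le CLe^{-cz}$, and \eqref{eq:Lambda} follows.

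\emph{Step 3: a bound on $\Gamma$.} For a long first codeword, let $\Delta$ be the reference height at the end of its stage 4. Put $U=(\min(\Delta^-,L)-\Theta)^+$ if this codeword ends in $d$, and $U=0$ in all other cases. We claim that
\begin{equation}\label{eq:Psi}
\Gamma\le\Psi:=CK^2+M+\Lambda+\beta L\one_{\mathrm{early}}-cU\one_{\mathrm{not\ early}} .
\end{equation}

If the first codeword is long and does not couple, all final heights are at most $\beta L$. If it couples, then just after the first occurrence of (a), (b) or (c), every run has height at most $M+\Lambda+C$. The height can then rise by at most $\beta L$, and by at most $\beta$ if the death is not early. This proves \eqref{eq:Psi} without its last term.

Suppose that $U>0$ and the death is not early. Since $\Delta<0$, the cycle dies in its first codeword. Let $t$ be the first pop of stage 4 at which the runs disagree or after which the reference height is at most $M$. Just after pop $t$, every run has height at most $M+\Lambda+C$.

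If $t$ is the first pop of stage 4, then at least $\e L/2$ pops remain, counting $t$. Otherwise $H_t>0$, so by the definition of $\Theta$ at least $(\Delta^--\Theta)/(h+1)$ pops remain. By (X3), every run descends by at least $cU-C$ during the pops after $t$. This proves \eqref{eq:Psi}. If $U$ is large, the same argument bounds all heights at the checkpoint by $\Psi+C$.

\emph{Step 4: the size of $\Delta$.} In this step we condition on the codeword being long and ending in $d$. In Case II, $\Delta/L\to-\e h$ in probability, so $\EE\min(\Delta^-,L)\ge cL$.

In Case I, $\EE\Delta\le0$ and $\EE\Delta^2\le CL$. We show that $\EE|\Delta|\ge c\sqrt L$, which then gives $\EE\min(\Delta^-,L)\ge c\sqrt L$. If $q$ is uniform, then $\Delta$ is a constant minus the information of $L-K$ outputs, and the bound follows from $\sigma>0$.

If $q$ is not uniform, write $\Delta=A_2+A_3-A_4$. Here $A_2$ is the height at the end of stage 2, $A_3$ is the information of the word $w$ pushed in stage 3, and $A_4$ is the information of the outputs of stage 4. Let $(\xi,u)$ be the state after stage 3, and let $\phi$ be the sign of $u-1/2$. Then $\EE\phi=0$, and we have three estimates.
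\begin{itemize}
\item Outside an event of probability at most $q(0)^m$, $\phi$ is a function of $w$. Since $w$ is independent of $A_2$, we get $\EE[\phi A_2]=o(1)$.
\item By the ordering used in stage 3, $A_3$ is a nondecreasing function of $u$. Hence $\EE[\phi A_3]\ge\frac12\EE|A_3-mh|\ge c\sqrt L$.
\item By (X3), $\phi$ is determined by $\xi$ and the first $K$ outputs of stage 4, outside an event of probability $Ce^{-cK}$. The bound on conditional means in Lemma \ref{lem:stat}(2) gives $|\EE[\phi A_4]|\le CK$.
\end{itemize}
Thus $\EE|\Delta|\ge\EE[\phi\Delta]\ge c\sqrt L$.

\emph{Step 5: conclusion.} Since $U\le L$, Steps 1--4 and Lemma \ref{lem:theta} give
\[
\EE_0\Psi\le
\begin{cases}
O(L^{0.3})-c\sqrt L&\text{in Case I},\\
\delta L+o(L)-cL&\text{in Case II}.
\end{cases}
\]
Taking $\delta<c/2$ and $L$ large yields the asserted inequality. Moreover, $\Psi\le-L^{0.45}$ with positive probability. On this event the death is not early and $U$ is large, so the first codeword is good.
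\end{proof}

We now fix $\delta$ and $L$.

\subsection{Reading the tower from the codewords}
Start a cycle at $\mathsf C_0$, and start a new cycle at the codeword following each death. These cycles are i.i.d. Let $\mathsf N$ be the number of them that start before $\mathsf C_n$.

The reference run is one of the runs in each cycle. So the sum of the values of $\Gamma$ over these $\mathsf N$ cycles is at least $-O_n-L$, where we use $\Gamma\ge-L$ for the last one. By Wald's identity and $\EE_0\Gamma\le-1$,
\begin{equation}\label{eq:N}
\EE_0\mathsf N\le C_L\Omega(n).
\end{equation}

Outside the first and last codewords of a cycle, all runs have the same outputs. Call a time $t$ \emph{$n$-bad} if two runs, started at the codeword containing $t-n$, have different outputs at $t$. By \eqref{eq:N}, the expected number of $n$-bad times in $[0,n)$ is at most $C_L\Omega(n)$. By stationarity, time $0$ is $n$-bad with $\PP$-probability at most $C_L\Omega(n)/n\to0$. If it is not, then $W_{[-n,0]}$ determines $X_0$. So $X$, and with it $Z$, is a finitary function of $W$.

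In Case I we need the rate for $Z_0$, which requires agreement on all of $[0,0^+]$. Consider a cycle with $\lambda>1$, and let $\alpha$ be the age at the start of its last codeword. This age is common to all runs. Put $\alpha=0$ if $\lambda=1$. For all but $2L+\alpha$ times $t$ in a cycle, the runs agree on $[t,t^+]$.

We check that $\EE_0\alpha<\infty$. Let $\Xi$ be the information of the outputs of $\mathsf C_0$ plus the maximum of $D_t$ over its pops. By (T3), $\Xi$ has finite moments. An earlier cycle with $G\le z$ that dies in $\mathsf C_0$ has height at most $z+\Xi+C_L$ at the start of $\mathsf C_0$, by Lemma \ref{lem:error}. By separation and mass transport,
\[
\PP_0(\alpha>z)\le\PP_0(G>z)+\EE_0\bigl[z+\Xi+C_L;\ \text{the age at time $0$ exceeds }z\bigr].
\]
This decays exponentially in $z$.

By Wald's identity, the expected number of times $t\in[0,n)$ for which the runs started at the codeword containing $t-n$ do not agree on $[t,t^+]$ is at most $C_L\sqrt n$. Also, $0^+$ has an exponential tail. Hence $W_{[-n,n]}$ determines $Z_0$ outside an event of probability $O(n^{-1/2})$.

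\subsection{Reading the codewords from the tower}
Condition on the past $\xi_0$ at time $0$ and on the codewords $\mathsf C_0,\mathsf C_1,\dots$. The initial value of $u$ is then uniform. At any later moment, let $A$ be the set of current values of $u$ for the runs with initial past $\xi_0$ that have produced the reference outputs so far. This set is an interval. Given these outputs as well, $u$ is uniform on $A$. Put $V=-\log|A|\ge0$, and call $A$ \emph{full} if $V=0$.

A push changes $V$ by the change of height. Now regard one pop, or several consecutive pops, as a single step. Such a step divides $[0,1]$ into pieces and maps each piece onto $[0,1]$. If the reference piece lies inside $A$, then $V$ is reset to $0$. Otherwise $V$ changes by the change of height plus the \emph{loss} $\log(|A|/|A\cap\text{piece}|)$. At most two pieces meet $A$ without lying inside it, so the conditional mean of the loss is at most $2/e<1$. When all runs agree at a step, $V$ simply changes by the change of height.

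Treat stage 4 as two steps, divided by the checkpoint. In a cycle the runs can disagree in at most $K+2+L\one_{\mathrm{early}}$ steps. All of them lie in the first stage of its first codeword or in its last codeword. Considering the last reset, if there is one, we get
\[
V_{\mathrm{end}}\le\max(V_{\mathrm{start}}+\Gamma,\ \beta L)+\text{total loss}.
\]
Now stop conditioning on the codewords of the cycle, which are independent of everything before it. Put $V_*=(\beta+1)L$. Since $\Gamma\ge-L$, Proposition \ref{prop:drift} shows that a cycle with $V_{\mathrm{start}}\ge V_*$ lowers $V$ by at least $1$ in conditional mean. Any cycle raises $V$ by at most $C_L$ in conditional mean.

Let $\Pi$ denote any word of length $n_1$ that consists of $n_0+1$ stars, a letter other than $a_-$, and $\tau(a_+)-1$ stars. By (X2), the next $n_1$ symbols after any past form such a word with probability at least $c$. The interval of values of $u$ that produce it lies in $[c_4,1-c_4]$, where $c_4=c_1^{n_0+2}$.

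Say that a \emph{signal} occurs if $A$ is full at the checkpoint of a long codeword ending in $d$, and the outputs from that checkpoint on are
\[
\Pi,\quad a_+,\quad *^{\tau(a_-)-1},\quad a_- .
\]
Let $T$ be the number of codewords up to the completion of the first signal.

\begin{lemma}\label{lem:signal}
$\PP_0(T>n)\le C_L\Omega(n)/n$.
\end{lemma}

\begin{proof}
Suppose that $V<V_*$ at the start of a cycle. In a good codeword the total loss is at most $2K+4$ with conditional probability at least $1/2$. When this happens, either $A$ is full at the checkpoint, or over the codeword $V$ falls by at least
\[
L^{0.4}-\beta B(K+1)-\beta-2K-4\ge1 .
\]
Since $V\ge0$, there is an $i\le V_*+1$ with the following property. With probability at least $c_L$, the next $i$ codewords are good and $A$ is full at the checkpoint of the last one.

At that checkpoint $u$ is uniform, so a word $\Pi$ follows with probability at least $c$. After $d$ is pushed, $u$ is uniform on $\cJ(d)$, which contains the interval of $a_+$. With probability $c_L$ the next $\tau(a_-)+1$ codewords are short. The output $a_+$ then has probability at least $c$, and leaves $u$ uniform. Each symbol of $*^{\tau(a_-)-1}a_-$ has the leftmost interval at its turn, and pushing $0$ only decreases $u$. So this word follows with probability at least $c_L$.

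Thus each visit to $\{V<V_*\}$ leads to a signal within $C_L$ cycles with probability at least $c_L$. By the drift of $V$, the expected number of cycles between such attempts is bounded. Hence the number $\mathsf N'$ of cycles up to the first signal is a stopping time with finite mean. Wald's identity and \eqref{eq:lambda} give
\[
\EE_0\min(T,n)\le\EE_0\mathsf N'\cdot\EE_0\min(\lambda,n)\le C_L\Omega(n).\qedhere
\]
\end{proof}

Suppose that a signal occurs, with $a_+$ at time $t_1$ and $a_-$ at time $t_2=t_1+\tau(a_-)$. Consider a second two-sided run, with arbitrary codewords, that has the same outputs on $[-n',t_2]$. Let $N$ be the number of letters among the outputs in $[-n',0)$. We claim that the two runs have the same codewords on $[0,t_1)$, provided that
\begin{equation}\label{eq:shadow}
t_1C_1\theta^Ne^{I_{t_1}}<c_4 .
\end{equation}
To prove this, follow the second run backwards, and write $u'$ for its value of $u$.

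Before pop $t_2$ we have $u'<q(0)^{\tau(a_-)+L+1}$. Undoing the pop of one of the preceding stars does not increase $u'$. Undoing a push of $k$ letters when $u'<q(0)^k$ shows that these letters are zeros, and divides $u'$ by $q(0)^k$. The codeword containing $t_2$ starts after $t_1$, because $\tau(a_-)>2L$. At its start, $u'<q(0)^{\tau(a_-)+1}$. By induction, each earlier codeword back to time $t_1$ ends in $0$, and so is short.

Before pop $t_1$, the value $u'$ lies in the interval of $a_+$, so the letter last pushed is $d$. Hence the second run also has a long codeword that ends just before $t_1$ with the letter $d$. Because of the word $\Pi$, at its checkpoint $u'\in[c_4,1-c_4]$.

At each earlier moment, let $v$ be the image of $u'$ under the affine map by which the \emph{reference} run carries $u$ from that moment to the checkpoint. The slope of this map is at most $e^{I_{t_1}}$. Undoing a pop therefore changes $v$ by at most $C_1\theta^Ne^{I_{t_1}}$.

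Since $A$ is full at the checkpoint, the preimage of $(0,1)$ just after any reference push lies in the interior of the interval of the pushed letter or word. So as long as $v\in(0,1)$, the second run has made the same push, and undoing it leaves $v$ unchanged. The last letter of a codeword determines the schedule of its program, so the two runs keep the same schedule. By \eqref{eq:shadow}, $v$ remains in $(0,1)$ all the way back to time $0$. This proves the claim.

If $T\le n$, then $t_2\le2Ln$. Outside an event of probability $C_L\Omega(n)/n$ we have $I_{2Ln}\le2(h+1)Ln$. By (X3), condition \eqref{eq:shadow} then holds with $n'=C_Ln$, outside a further exponentially unlikely event. Together with Lemma \ref{lem:signal}, this shows that $W$ is a finitary function of $X$ with
\[
\PP(R>n)\le C_L\Omega(n)/n .
\]
Since $X$ is a finitary function of $Z$ with exponential tail, and $\Omega(n)=O(\sqrt n)$ in Case I, Proposition \ref{prop:main} is proved. \qed

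\subsection{Proof of Theorem \ref{thm:A}}
Assume (1). Take an even $d$ with $\log(d+1)>h$. By continuity there is a vector as in Case II with entropy $h$. By Proposition \ref{prop:main}, $Z$ is finitarily isomorphic to the finite mixing Markov chain $W$. Finite mixing Markov chains of equal entropy are finitarily isomorphic \cite{KS2}, and (2) follows. Clearly (2) implies (3).

Assume (3); here we use the standard argument (cf.\ \cite{Ru2}). The process $Z$ is mixing, which forces (T1). Some finite word of the i.i.d.\ process forces $Z_0$ to lie in the base of the tower. Looking at disjoint windows, we see that the probability of no visit to the base during $[0,n)$ is exponentially small. This probability equals $\int(\tau-n)^+d\mu/\int\tau\,d\mu$, so (T2) holds. \qed

\subsection{Proof of Theorem \ref{thm:B}}
(1) Unless $q$ is uniform and $\sigma=0$, we are in Case I. The statement then follows from Proposition \ref{prop:main} and the relation between $W$ and $Y$.

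In the remaining case, Lemma \ref{lem:stat} shows that $Z$ is the measure of maximal entropy of the loop shift with one loop of length $\tau(a)$ for each letter $a$. By (T1) and (T2), this shift is mixing and strongly positive recurrent. Boyle, Buzzi and G\'omez \cite{BBG} proved that the measures of maximal entropy of any two such Markov shifts of equal entropy are finitarily isomorphic, with exponential tails in both directions. Apply this to the loop shift and the full shift on $d+1$ symbols.

(2) We follow the argument of \cite{HP}. Let $Y$ be the image of $Z$. Let $I^Y$ and $I^Z$ be minus the logarithms of the probabilities of the words $Y_{[0,n)}$ and $Z_{[0,n)}$. The difference $I^Y-I^Z$ is at most the conditional information of the first word given the second. Hence
\[
\EE(I^Y-I^Z)^+\le H\bigl(Y_{[0,n)}\,\big|\,Z_{[0,n)}\bigr)\le2\log(d+1)\,\EE\min(R,n).
\]
By Lemma \ref{lem:stat}, $\EE(I^Y-I^Z)=O(1)$. By the same lemma,
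\[
\EE|I^Y-I^Z|\ge\bigl|\,\EE|I^Y-nh|-\EE|I^Z-nh|\,\bigr|=\bigl(\sqrt{2/\pi}\,|\sigma-\sigma_q|+o(1)\bigr)\sqrt n .
\]
Combining these estimates gives the result. \qed

\end{document}
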